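\documentclass[12pt,a4paper]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Remarks on the Hofer growth of autonomous Hamiltonian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
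We consider the question of whether the Hofer norm of an autonomous Hamiltonian flow on a closed
symplectic manifold must either stay bounded or grow linearly in time. The answer is no. By lifting
isotopies of a square through a family of symplectic reductions, and recording what the lifts cost, we
construct smooth flows whose norm is comparable to $t^\alpha$ for any rational $0<\alpha<1$. The rate
$\sqrt t$, and every concave rate slower than all powers, occur in dimension six. We also find flows of
intermediate growth on all irrational linear four-tori and on simply connected six-manifolds. Each closed
symplectic manifold retains a gap below linear growth, but no gap is common to all of them.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold. The Hofer norm~\cite{Hofer} of
$\phi\in\Ham(M,\omega)$ is
\[
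\|\phi\| := \inf \int_0^1 \osc F_t \, dt\,,\qquad \osc := \max - \min\,,
\]
where the infimum runs over the time dependent Hamiltonians $F_t$ with time one map $\phi$.

A function $H\in C^\infty(M)$ generates a one-parameter subgroup $\phi_H^t$. Since
$t\mapsto\|\phi^t_H\|$ is continuous and subadditive, we can define
\[
\rho(H) := \lim_{t\to\infty} \frac{\|\phi_H^t\|}{t} = \inf_{t>0} \frac{\|\phi_H^t\|}{t}\,.
\]
The flow has \emph{linear growth} if $\rho(H)>0$. It has \emph{intermediate growth} if $\rho(H)=0$ and
$\|\phi_H^t\|$ is unbounded. We write $A(t)\asymp B(t)$ when $A/B$ and $B/A$ are both bounded for large $t$.

\begin{example}
The flow of $\cos (2\pi x)$ on the standard torus $\T^2=\R^2/\Z^2$ has linear growth (cf.~\cite{Pol}).
\end{example}

\begin{example} \label{ex:commutator}
Suppose that $\psi\in\Ham(M,\omega)$ displaces the support of $F\in C^\infty(M)$, and let
$H=F-F\circ\psi^{-1}$. Then $\phi_H^t = \phi_F^t\,\psi\,\phi_F^{-t}\,\psi^{-1}$. The Hofer norm is
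conjugation invariant, so
\[
\|\phi_H^t\|\leq 2\|\psi\|\,,\ \forall\, t\,.
\]
This way of using commutators is classical (cf.~\cite{EP, Sikorav}).
\end{example}

The \emph{growth dichotomy} problem asks whether these two types of behaviour are the only ones:
\begin{center}
is every autonomous Hamiltonian flow either bounded or of linear growth?
\end{center}
It goes back to Polterovich--Siburg~\cite{PS} and to Polterovich's book~\cite[Ch.~8]{Pol}; see~\cite{PR, BFPS}
for later accounts. The following theorem collects the main positive results. On open manifolds,
Hamiltonians are taken with compact support.

\begin{theorem} \label{thm:known} \
\begin{itemize}
\item[(i)]~\cite{Sikorav} On $\R^{2n}$ every autonomous flow is bounded.
\item[(ii)]~\cite{PS} On an open surface of infinite area every autonomous flow is bounded or has linear growth.
\item[(iii)]~\cite{BFPS} The same dichotomy holds on $S^2$.
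\end{itemize}
\end{theorem}

The related question of whether a flow can return close to the identity has recently been studied by
Alizadeh and Shelukhin~\cite{AS}. To our knowledge, no flow of intermediate growth was known. We will show
that such flows exist, and that their rate of growth can often be prescribed.

\begin{theorem} \label{thm:powers} (Cf. \S~\ref{ssec:powers}.)
For each integer $k\geq 1$ there is a closed aspherical symplectic manifold $M_k$, of dimension $2k+4$,
with the following property. For every integer $m\geq 1$ there is $H\in C^\infty(M_k)$ with
\[
\|\phi_H^t\| \asymp t^{k/(k+m)}\,.
\]
Hence every rational number in $(0,1)$ is the growth exponent of a smooth autonomous flow, and the
growth $\sqrt t$ occurs in dimension six.
\end{theorem}

\begin{theorem} \label{thm:slow} (Cf. \S~\ref{ssec:slow}.)
Let $G:[0,\infty)\to[0,\infty)$ be continuous, concave and unbounded, with $G(0)=0$ and
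$G(t)=O(t^\alpha)$ for every $\alpha>0$. Then there is $H\in C^\infty(M_1)$ with
$\|\phi_H^t\|\asymp G(t)$.
\end{theorem}

The dichotomy already fails in dimension four, for instance on the product of two $2$-tori whose areas
have irrational ratio.

\begin{theorem} \label{thm:four} (Cf. \S~\ref{ssec:four}.)
Let $\omega$ be a symplectic form with constant coefficients on $\T^4=\R^4/\Z^4$ that is not a real multiple
of a rational form. Then there is $H\in C^\infty(\T^4)$ with $\rho(H)=0$ and $\|\phi_H^t\|\to\infty$ as
$t\to\infty$.
\end{theorem}

Our last theorem shows that the fundamental group is not responsible for these phenomena. It also describes
what is left of the dichotomy. Call $G:(0,\infty)\to(0,\infty)$ \emph{sublinear} if $G(t)/t\to 0$ as $t\to\infty$.

\begin{theorem} \label{thm:gap} \
\begin{itemize}
\item[(i)] (Cf. \S~\ref{ssec:simply}.) For every sublinear $G$ there are a closed simply connected symplectic
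$6$-manifold $N$ and $H\in C^\infty(N)$ such that
\[
\rho(H)=0\,,\quad \lim_{t\to\infty}\|\phi_H^t\|=\infty \quad\text{and}\quad
\limsup_{t\to\infty}\frac{\|\phi_H^t\|}{G(t)}=\infty\,.
\]
\item[(ii)] (Cf. \S~\ref{ssec:gap}.) For every closed symplectic manifold $M$ there is a sublinear function
$G_M$ such that each $H\in C^\infty(M)$ satisfies either $\rho(H)>0$ or $\|\phi_H^t\|=O(G_M(t))$.
\end{itemize}
\end{theorem}

\begin{remark} \label{rmk:products}
All the examples keep the stated growth properties when $H$ is pulled back to the product with an arbitrary
closed symplectic manifold (cf. Lemma~\ref{lem:product}). So the dichotomy fails in every dimension
$2n\geq 4$, and it fails on simply connected manifolds in every dimension $2n\geq 6$.
\end{remark}

The idea behind the proofs comes from Abreu and Macarini~\cite[\S~3]{AM}. They observed that a Hamiltonian
isotopy of a reduced space can be lifted, and that the lift displaces the preimage of whatever was
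displaced below. Together with cartesian products, this let them transfer Lagrangian intersection results
between toric manifolds. Borman~\cite{Borman} applied the same lifting to quasi-morphisms.

Here we lift one fixed isotopy of a square to all the levels of a family of reductions, in which the
square has area $1/|f(s)|$ at level $s$. The cost of the lift is of order $1/|f(s)|$, and the energy-capacity
inequality shows that it cannot be lowered (Section~\ref{sec:rmk-1}). For a Hamiltonian of the type in
Example~\ref{ex:commutator}, with amplitude $g(s)$, the level $s$ then contributes about
\[
\min\big(t\,|g(s)|\,,\ 1/|f(s)|\big)
\]
to the norm at time $t$. If $f(s)=g(s)=s$, the largest contribution is $\sqrt t$.

Two known constructions guide the examples. The reduced spaces of $M_1$ are compact versions of the phase
space of a charge on $\T^2$ in a constant magnetic field, whose energy levels are
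displaceable (cf.~\cite{CFP}). The simply connected example uses Zehnder's hypersurfaces without closed
characteristics~\cite{Zehnder}, which Usher~\cite{Usher2} has carried over to many other manifolds.

\begin{remark}
We do not know whether a smooth flow on a closed manifold can grow like $t^\alpha$ with $\alpha$ irrational.
Our constructions also say nothing about $\CP^n$, $n\geq 2$, or about the standard symplectic tori.
\end{remark}

\section{First Remark: Lifting through a Family of Reductions}
\label{sec:rmk-1}

\subsection{Conventions and background}

We write $X_H$ for the Hamiltonian vector field of $H$, and normalize the Poisson bracket by
$X_H(F)=\{F,H\}$. The path $\phi_F^{-t}\phi_H^t$ is generated by $(H-F)\circ\phi_F^t$, so
\begin{equation} \label{eq:lipschitz}
\|\phi_H^t\| \leq \|\phi_F^t\| + t\,\osc(H-F)\,,\ \forall\, t\geq 0\,.
\end{equation}

The only non-elementary result that we need is the following energy-capacity inequality. Here and below,
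periodic orbits may be multiply covered.

\begin{theorem}[Usher~\cite{Usher1}] \label{thm:usher}
Let $M$ be a closed symplectic manifold and $K:M\to[0,\infty)$ a smooth function such that $K^{-1}(0)$ and
$K^{-1}(\max K)$ have non-empty interior. Assume that $X_K$ has no non-constant periodic orbit of period at
most $1$ that is contractible in $M$. If $\phi\in\Ham(M,\omega)$ displaces $\supp K$, then
$\|\phi\|\geq \max K$.
\end{theorem}

\subsection{Boxes}

Let $Q:=(0,1)^2$, with coordinates $(u,v)$ and bracket $\{u,v\}=1$. We also regard $Q$ as an open subset
of $\T^2$.

\begin{defn} \label{defn:box}
Let $I$ be an open interval and $f\in C^\infty(I)$. A \emph{box with bracket $f$} in $M$ is an open set
$U\subset M$, together with a proper surjective submersion
\[
(c,\pi)=(c,u,v):U\to I\times Q\,,
\]
such that
\[
\{c,u\}=\{c,v\}=0 \quad\text{and}\quad \{u,v\}=f(c)\,.
\]
The box is \emph{essential} if no periodic orbit of $X_c$ is contractible in $M$.
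\end{defn}

When $c$ generates a free circle action, $\pi$ descends to each reduced space $c^{-1}(s)/S^1$. If $f(s)\neq 0$,
it is a Poisson map from that reduced space onto a square of area $1/|f(s)|$.

\begin{example} \label{ex:model}
Let $D$ be a closed disc with an area form $\sigma$ of total area $B$. Suppose that
$(D\times[-r,r]\times S^1,\ \sigma+ds\wedge dz)$ is symplectically embedded in $M$. The interior of $D$ is
symplectomorphic to a square of area $B$. Hence the interior of $D\times[-r,r]\times S^1$ is a box, with
$c=s$ and constant bracket $1/B$. Its reduced spaces are copies of the interior of $D$. It is essential if the
$S^1$ factor has infinite order in $\pi_1(M)$.
\end{example}

If $a\in C_c^\infty(I)$ and $b\in C_c^\infty(Q)$, then $a(c)\,b(\pi)$ has compact support in $U$. We extend it by
zero to $M$. The next lemma is the lifting lemma of~\cite{AM} in this setting.

\begin{lemma} \label{lem:lift}
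Suppose that $H\in C^\infty(M)$ agrees with $a(c)\,b(\pi)$ on $U$. Then $\phi^t_H$ preserves $U$ and $c$, and
\[
\pi\circ\phi_H^t = \phi_b^{\,t\,a(s)f(s)}\circ\pi \quad\text{on $c^{-1}(s)$}\,,\ \forall\, s\in I\,.
\]
\end{lemma}

\begin{proof}
The restriction of $X_H$ to $U$ has compact support, so $U$ is invariant. On $U$ we have
\[
\{c,H\}=0\,,\quad \{u,H\}=a(c)f(c)\,\partial_v b \quad\text{and}\quad \{v,H\}=-a(c)f(c)\,\partial_u b\,.
\]
These are the equations of the flow of $b$ on $Q$, run at the constant speed $a(c)f(c)$.
\end{proof}

\subsection{The two estimates} \label{ssec:data}

We fix the following data on $Q$ for the rest of the paper.
\begin{itemize}
\item[-] A function $b\in C_c^\infty(Q)$ whose time one map $\tau:=\phi_b^1$ is not the identity, and an open disc
$E\subset Q$ with $\tau(E)\cap E=\emptyset$.
\item[-] A function $h_0\in C_c^\infty(E)$ with $\phi^1_{h_0}\neq{\rm id}$. We set
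\[
h:=h_0-h_0\circ\tau^{-1}\,.
\]
\item[-] A closed round disc $\Delta\subset Q$ with $\phi_h^1(\Delta)\cap\Delta=\emptyset$. It exists because
$\phi^1_h=\phi^1_{h_0}$ on $E$.
\item[-] A radial function $\ell\geq 0$, supported in $\Delta$ and equal to its maximum $\kappa>0$ near the
center. After multiplying it by a small constant, we can assume that its non-constant orbits have period
at least $2$.
\end{itemize}
Let $C:=2\max|h|+8\max|b|$. Note that $\kappa$ and $C$ do not depend on any manifold or box.

\begin{prop} \label{prop:main}
Let $U\subset M$ be a box with bracket $f$. Let $g\in C_c^\infty(I)$, $H:=g(c)\,h(\pi)$ and $t>0$.
\begin{itemize}
\item[(i)] If $g=g_1+g_2$, with $g_1,g_2\in C_c^\infty(I)$ and $|f|\geq\delta>0$ on $\supp g_2$, then
\[
\|\phi_H^t\| \leq C\left( t\max|g_1| + \frac{1}{\delta}\right).
\]
\item[(ii)] If the box is essential and $t\,g(s)f(s)=1$ for some $s\in I$, then
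\[
\|\phi_H^t\| \geq \frac{\kappa}{|f(s)|}\,.
\]
The same bound holds for any smooth function on $M$ that agrees with $H$ on $U$.
\end{itemize}
\end{prop}

\begin{proof}
To prove (i), let $\chi\in C_c^\infty(I)$ take values in $[0,1]$, be equal to $1$ on $\supp g_2$ and be supported
in $\{|f|>\delta/2\}$. Put $a:=\chi/f$ and let $\psi$ be the time one map of $a(c)\,b(\pi)$. Then
\[
\|\psi\| \leq \osc\big(a(c)\,b(\pi)\big) \leq \frac{4\max|b|}{\delta}\,.
\]
By Lemma~\ref{lem:lift}, $\psi$ covers $\tau$ on every level $c^{-1}(s)$ with $s\in\supp g_2$. Hence $\psi$
displaces the support of $F:=g_2(c)\,h_0(\pi)$, and
\[
H_2 := g_2(c)\,h(\pi) = F-F\circ\psi^{-1}\,.
\]
Example~\ref{ex:commutator} gives $\|\phi^t_{H_2}\|\leq 8\max|b|/\delta$. Since
$\osc(H-H_2)\leq 2\max|g_1|\max|h|$, the claim follows from~(\ref{eq:lipschitz}).

To prove (ii), choose a compact interval $J\subset I$, with $s$ in its interior, so small that
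\[
0<|f(s')|<2|f(s)| \quad\text{and}\quad \phi_h^{\,t\,g(s')f(s')}(\Delta)\cap\Delta=\emptyset\,,\ \forall\, s'\in J\,.
\]
By Lemma~\ref{lem:lift}, $\phi_H^t$ displaces $(c,\pi)^{-1}(J\times\Delta)$. This uses only the values of $H$
on $U$. Let $\chi:I\to[0,1]$ be smooth, supported in $J$ and equal to $1$ near $s$. Define
\[
K:=\frac{\chi(c)\,\ell(\pi)}{|f(s)|}\,.
\]
The support of $K$ is displaced by $\phi_H^t$. Moreover $K$ vanishes on a non-empty open set, and equals its
maximum $\kappa/|f(s)|$ on another one. It remains to check the condition on periodic orbits in
Theorem~\ref{thm:usher}.

Let $x$ be a non-constant periodic orbit of $X_K$ with period at most $1$. It lies in a level $c^{-1}(s')$ with
$s'\in J$. By Lemma~\ref{lem:lift}, $\pi\circ x$ is an orbit of $\ell$ run at speed $\chi(s')f(s')/|f(s)|$. This
speed has absolute value less than $2$, so our choice of $\ell$ forces $\pi\circ x$ to be constant. As
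$f(s')\neq 0$, we get $\chi(s')\,d\ell=0$ at the point $\pi(x)$. Therefore
\[
X_K = \frac{\chi'(s')\,\ell(\pi(x))}{|f(s)|}\, X_c \quad\text{along $x$}\,,
\]
and the coefficient is constant. So $x$ is a reparametrized periodic orbit of $X_c$, and it is not
contractible in $M$.
\end{proof}

\section{Second Remark: Products and Disjoint Unions}
\label{sec:rmk-2}

The estimates of Proposition~\ref{prop:main} see only the bracket of a box. This makes it easy to pass
to larger manifolds and to use many boxes at once.

\begin{lemma} \label{lem:product}
Let $U\subset M$ be an essential box with bracket $f$, and let $M'$ be any closed connected symplectic manifold.
Then $U\times M'\subset M\times M'$ is an essential box with bracket $f$.
\end{lemma}

\begin{proof}
Pull back $c$ and $\pi$ by the first projection. The brackets do not change, and the resulting map is
proper because $M'$ is compact. A contractible periodic orbit of $X_c$ in $M\times M'$ would project to one in $M$.
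\end{proof}

All our examples are deduced from Proposition~\ref{prop:main}, so this lemma justifies
Remark~\ref{rmk:products}.

\begin{prop} \label{prop:sum}
Let $U_1,U_2,\ldots\subset M$ be pairwise disjoint essential boxes, with maps $(c_j,\pi_j):U_j\to I_j\times Q$ and
constant brackets $\delta_j>0$, where $\delta_j\to0$. Choose $g_j\in C_c^\infty(I_j)$ with $\max g_j=1$ and put
$H_j:=g_j(c_j)\,h(\pi_j)$. Let $\eta_j>0$ be small enough for
\[
H:=\sum_{j\geq1}\eta_jH_j
\]
to converge in $C^\infty(M)$. Then $\rho(H)=0$ and
\[
\|\phi_H^t\|\geq\frac{\kappa}{\delta_j} \quad\text{whenever}\quad t\geq\frac{1}{\eta_j\delta_j}\,.
\]
In particular $\|\phi^t_H\|\to\infty$ as $t\to\infty$.
\end{prop}

\begin{proof}
By part (i) of Proposition~\ref{prop:main}, with first summand zero, the flow of $\eta_jH_j$ has norm at
most $C/\delta_j$ at all times. These flows have disjoint supports, so the flow of a partial sum is their
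composition. By~(\ref{eq:lipschitz}),
\[
\|\phi_H^t\| \leq \sum_{j\leq p}\frac{C}{\delta_j} + t\,\osc\Big(\sum_{j>p}\eta_jH_j\Big)\,,\ \forall\, p\geq1\,.
\]
Dividing by $t$, and letting first $t\to\infty$ and then $p\to\infty$, gives $\rho(H)=0$.

If $t\,\eta_j\delta_j\geq1$, the intermediate value theorem gives $s\in I_j$ with $t\,\eta_jg_j(s)\,\delta_j=1$.
Since $H=\eta_jH_j$ on $U_j$, the lower bound is part (ii) of Proposition~\ref{prop:main}.
\end{proof}

\section{First Application: Prescribed Rates of Growth}
\label{sec:rates}

\subsection{The manifolds $M_k$} \label{ssec:Mk}

Fix $k\geq1$. Let $R:=\Z[J]/(J^{k+1})$, and write the elements of $R\otimes\R$ as $a=\sum_{i=0}^ka_iJ^i$. The
element $1+cJ$ is invertible in $R\otimes\R$ for every $c\in\R$, and $1+J$ is invertible in $R$.

Let $A$ be the ring endomorphism of $R$ defined by $A(J)=J(1+J)^{-1}$. Its matrix in the basis $J^i$ is
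triangular with ones on the diagonal, so $A$ is an automorphism. Extended to $R\otimes\R$, it satisfies
\begin{equation} \label{eq:A}
A(1+cJ)=(1+J)^{-1}\big(1+(c+1)J\big)\,.
\end{equation}
Let $\Gamma$ be the group of transformations of $\R\times(R\otimes\R)$ generated by
\[
T_w(c,a):=\big(c,\ a+(1+cJ)w\big)\,,\ w\in R\,,\quad\text{and}\quad S(c,a):=\big(c+1,\ A(a)\big)\,.
\]
In the coordinates $(c,a_0,\ldots,a_k)$ these maps are affine, with linear part in $GL_{k+2}(\Z)$. In the
coordinates $(c,y)$, where
\[
y:=(1+cJ)^{-1}a\,,
\]
equation~(\ref{eq:A}) shows that they become
\[
T_w(c,y)=(c,\ y+w) \quad\text{and}\quad S(c,y)=\big(c+1,\ (1+J)^{-1}A(y)\big)\,.
\]
The map $y\mapsto(1+J)^{-1}A(y)$ is an automorphism of the lattice $R$. Hence $\Gamma$ acts freely and properly,
and the quotient $B_k$ is the mapping torus of a linear automorphism of $\T^{k+1}$.

The integer combinations of $dc,da_0,\ldots,da_k$ form a $\Gamma$-invariant bundle of lattices, which descends
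to $\Lambda\subset T^\ast B_k$. Its local sections are closed $1$-forms, so the canonical symplectic form descends to
\[
M_k:=T^\ast B_k/\Lambda\,.
\]
This is a closed manifold of dimension $2k+4$. Write covectors as $z\,dc+\sum_i\theta_i\,da_i$. The universal cover
of $M_k$ is then $\R^{2k+4}$, with Darboux coordinates $(c,z),(a_0,\theta_0),\ldots,(a_k,\theta_k)$.

\begin{lemma} \label{lem:Mk}
$M_k$ contains an essential box with $I=(-1/2,1/2)$ and bracket $f(s)=s^k$.
\end{lemma}

\begin{proof}
The part $W$ of $M_k$ lying over $|c|<1/2$ is the quotient of $I\times(R\otimes\R)\times\T^{k+2}$ by the cotangent
lifts of the maps $T_w$. The lift of $T_w$ fixes $c$ and every $\theta_i$, and acts on the other coordinates by
\[
y\mapsto y+w\,,\qquad z\mapsto z-\sum_i\theta_i\,(Jw)_i\,.
\]
Therefore $(c,y_k,\theta_0)$ is a well defined proper surjective submersion $W\to I\times\T^2$. Since
\[
y_k=a_k-c\,a_{k-1}+\cdots+(-c)^ka_0\,,
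\]
we have
\[
\{c,y_k\}=\{c,\theta_0\}=0 \quad\text{and}\quad \{y_k,\theta_0\}=\pm c^k\,.
\]
Take $u:=\pm y_k$, with the sign that makes $\{u,\theta_0\}=c^k$, and $v:=\theta_0$. The preimage of $I\times Q$ under
$(c,u,v)$ is a box with bracket $s^k$. It is essential because $X_c=\pm\partial_z$ has no periodic orbits in the
universal cover.
\end{proof}

\begin{remark}
The reduction of $W$ at level $c=s$ is the torus $\T^{2k+2}$ with the form
\[
\sum_{i=0}^k dy_i\wedge d\theta_i + s\sum_{i=1}^k dy_{i-1}\wedge d\theta_i\,.
\]
Its volume is independent of $s$. The fibers of $(u,v)$, on the other hand, have symplectic volume proportional to
$|s|^k$, which is what makes room for a square of area $|s|^{-k}$. For $k=1$, the parameter $s$ is the strength
of a magnetic field on the $2$-torus with coordinates $(y_0,\theta_1)$.
\end{remark}

\begin{prop} \label{prop:rate}
Let $g\in C_c^\infty(I)$ be positive and non-decreasing on $(0,1/4]$, with $|g(-s)|\leq g(s)$ for
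$0\leq s\leq1/4$. Let $H:=g(c)\,h(\pi)\in C^\infty(M_k)$. For $t\geq4^k/g(1/4)$, define $\eps(t)\in(0,1/4]$ by
\[
t\,g(\eps(t))\,\eps(t)^k=1\,.
\]
Then
\[
\kappa\,\eps(t)^{-k} \leq \|\phi_H^t\| \leq (1+2^k)\,C\,\eps(t)^{-k}\,.
\]
\end{prop}

\begin{proof}
The function $g(s)s^k$ is strictly increasing on $[0,1/4]$ and vanishes at $0$, so $\eps=\eps(t)$ is well defined.
The lower bound is part (ii) of Proposition~\ref{prop:main} with $s=\eps$.

For the upper bound, take a cut-off $\chi:I\to[0,1]$ supported in $[-\eps,\eps]$ and equal to $1$ on
$[-\eps/2,\eps/2]$. Apply part (i) of Proposition~\ref{prop:main} with $g_1=\chi g$, $g_2=(1-\chi)g$ and
$\delta=(\eps/2)^k$. The result follows because $t\max|g_1|\leq t\,g(\eps)=\eps^{-k}$.
\end{proof}

\subsection{Application 1: powers} \label{ssec:powers}

Let $g\in C_c^\infty(I)$ be equal to $s^m$ on $[-1/4,1/4]$. Then $\eps(t)=t^{-1/(k+m)}$, and
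Proposition~\ref{prop:rate} gives
\[
\kappa\, t^{k/(k+m)} \leq \|\phi_H^t\| \leq (1+2^k)\,C\, t^{k/(k+m)}\,,\ \forall\, t\geq 4^{k+m}\,.
\]
This proves Theorem~\ref{thm:powers}. \qed

\subsection{Application 2: rates slower than all powers} \label{ssec:slow}

Take $k=1$ and let $G$ be as in Theorem~\ref{thm:slow}. Being concave and unbounded, $G$ is strictly increasing.
For $j\geq2$, define $t_j$ and $\gamma_j$ by
\[
G(t_j)=2^j \quad\text{and}\quad \gamma_j:=\frac{2^j}{t_j}\,.
\]
By concavity $G(t)/t$ is non-increasing, and hence so is the sequence $\gamma_j$. For every $r\geq1$ we have
$2^j=O(t_j^{1/(r+1)})$, that is $\gamma_j=O(2^{-rj})$.

Let $\beta:\R\to[0,1]$ be smooth and non-decreasing, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$.
The decay of $\gamma_j$ implies that the series
\[
\sum_{j\geq2}(\gamma_j-\gamma_{j+1})\,\beta(2^js)
\]
converges uniformly with all its derivatives. Its sum is non-decreasing, vanishes for $s\leq0$ and takes the value
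$\gamma_j>0$ at $s=2^{-j}$. Let $g\in C_c^\infty(I)$ agree with this sum on $[-1/4,1/4]$.

Then Proposition~\ref{prop:rate} applies, and $\eps(t_j)=2^{-j}$. For $t_j\leq t\leq t_{j+1}$, both $G(t)$ and
$1/\eps(t)$ lie in $[2^j,2^{j+1}]$. Hence $\|\phi_H^t\|\asymp G(t)$, which proves Theorem~\ref{thm:slow}. \qed

\section{Second Application: Dimension Four}
\label{sec:four}

On an irrational $4$-torus the reduced spaces of a circle action can be dense surfaces of infinite area. We
will fit infinitely many disjoint boxes along one of them.

\subsection{Application 3: irrational four-tori} \label{ssec:four}

Let $\omega$ be as in Theorem~\ref{thm:four}. We first claim that, for some $e\in\Z^4$, the covector
$\iota_e\omega$ is not a real multiple of a rational one.

Suppose not. For the standard basis, write $\iota_{e_i}\omega=\lambda_ir_i$ with $r_i$ rational and
$\lambda_i\neq0$. The $r_i$ are linearly independent. Since $\lambda_1r_1+\lambda_ir_i=\iota_{e_1+e_i}\omega$ is
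also a multiple of a rational covector, every ratio $\lambda_i/\lambda_1$ is rational. Then $\omega/\lambda_1$ is
rational, a contradiction.

We can take $e$ primitive, and choose a splitting $\T^4=\T^3\times S^1$ in which $e=\partial_z$ is tangent to the
last factor. Then
\[
\omega=\sigma+\nu\wedge dz\,,
\]
where $\sigma$ and $\nu$ are constant forms on $\T^3$, $\sigma\wedge\nu\neq0$, and $\nu$ is not a multiple of a
rational form. Let $L\subset\T^3$ be a leaf of $\ker\nu$. It is a dense, injectively immersed plane or cylinder, on which
$\sigma$ is an area form. Let $w$ be the constant vector field with $\iota_w\sigma=0$ and $\nu(w)=1$.

Given a smooth closed disc $D\subset L$, the map
\[
D\times[-r,r]\to\T^3\,,\quad (x,s)\mapsto x+sw\,,
\]
is an embedding for small $r>0$. We then call its image a \emph{thickening} of $D$. This map pulls back $\sigma$ to
$\sigma|_D$ and $\nu$ to $ds$. By Example~\ref{ex:model}, a thickening of a disc of area $B$ gives, after taking the
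product with $S^1$, an essential box in $\T^4$ with bracket $1/B$.

\begin{lemma} \label{lem:thick}
Let $X\subset\T^3$ be a finite union of pairwise disjoint thickenings, and let $B>0$. Then some disc of area $B$ in
$L$ has a thickening disjoint from $X$.
\end{lemma}

\begin{proof}
Each thickening meets $L$ in a union of discs of the form $D+sw$. It is contained in a slightly larger foliation
chart, so these discs form a locally finite family in the leaf topology. Thus $L\cap X$ is a locally finite union
of pairwise disjoint smooth closed discs, and $L\setminus X$ is a connected open surface.

The set $X$ is a finite disjoint union of closed $3$-balls, so its complement is non-empty and open. This complement
contains a linear foliation chart whose plaques all have the same area. Being dense, $L$ contains infinitely many of
those plaques. Hence $L\setminus X$ has infinite area.

Take finitely many disjoint closed discs in $L\setminus X$ with total area greater than $B$, and join them by thin
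bands into a single disc. That disc contains a smooth closed disc $D$ of area $B$. Since $D$ and $X$ are compact and
disjoint, any sufficiently thin thickening of $D$ misses $X$.
\end{proof}

Applying the lemma inductively with $B=1,2,3,\ldots$, we obtain pairwise disjoint essential boxes in $\T^4$ with brackets
$\delta_j=1/j$. Theorem~\ref{thm:four} now follows from Proposition~\ref{prop:sum}. \qed

\section{Third Application: Gaps below Linear Growth}
\label{sec:gap}

So far our boxes were essential because the orbits of $X_c$ had infinite order in the fundamental group. A box is also
essential when $X_c$ has no periodic orbits at all, and that can happen in a simply connected manifold.

\subsection{Application 4: simply connected examples} \label{ssec:simply}

Let $\theta\in\R$. On $\T^6$, with coordinates $(c,z_1,z_2,u,v_1,v_2)$, consider the constant Poisson structure whose only
non-zero brackets of coordinates are, up to antisymmetry,
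\[
\{c,z_1\}=1\,,\quad \{c,z_2\}=\sqrt2\,,\quad \{z_2,v_2\}=1\,,\quad \{u,v_1\}=1\,,\quad \{u,v_2\}=\theta\,.
\]
Its Pfaffian is $\pm1$, so it comes from a constant symplectic form $\omega_\theta$. The vector field
$X_c=-(\partial_{z_1}+\sqrt2\,\partial_{z_2})$ has no periodic orbits.

The involution $x\mapsto-x$ preserves $\omega_\theta$. It has $64$ fixed points, all of them with $c\in\{0,1/2\}$. Near
each one, the quotient $\T^6/\pm1$ is symplectically a neighborhood of the origin in $\C^3/\pm1$. Remove a small ball modulo
$\pm1$ around each singular point, and collapse the orbits of the free Hopf action of $S^1/\pm1$ on the boundary $\RP^5$.
This symplectic cut~\cite{Lerman} produces a closed symplectic manifold $N_\theta$.

The space $\T^6/\pm1$ is the quotient of $\R^6$ by the group $\Z^6\rtimes\{\pm1\}$, which is generated by elements with
fixed points. It is therefore simply connected, by Armstrong's theorem~\cite{Armstrong}. The cut replaces cones over $\RP^5$
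by disc bundles over $\CP^2$. Both are simply connected, so van Kampen's theorem shows that $\pi_1(N_\theta)=1$.

The slab $\{1/8\leq c\leq3/8\}\subset\T^6$ is disjoint from its image under the involution. If the balls are small, it
embeds symplectically in $N_\theta$. Fix pairwise disjoint open intervals $I_j\subset(1/8,3/8)$, $j\geq1$, and functions
$g_j\in C_c^\infty(I_j)$ with $\max g_j=1$. For integers $p$ and $q\geq1$, put
\[
v_{p,q}:=q\,v_2-p\,v_1\,,\quad\text{so that}\quad \{c,u\}=\{c,v_{p,q}\}=0\,,\quad \{u,v_{p,q}\}=q\theta-p\,.
\]
The preimage of $I_j\times Q$ under $(c,u,v_{p,q})$ is then an essential box in $N_\theta$ with constant bracket
$q\theta-p$. Boxes with different values of $j$ are disjoint.

Now let $G$ be sublinear. The function $g_j(c)\,h(u,v_{p,q})$ on the slab does not depend on $\theta$. Choose
$\eta=\eta(j,p,q)\in(0,1]$ so that $\eta$ times this function has $C^j$ norm at most $2^{-j}$ in the flat metric. Then choose
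$d=d(j,p,q)\in(0,1/j)$ so small that
\begin{equation} \label{eq:liouville}
j\,G(t)\leq\kappa\,\eta\,t\,,\ \forall\, t\geq\frac{1}{\eta\,d}\,.
\end{equation}
For each $j$, the set
\[
\big\{\theta\in\R\,:\ 0<q\theta-p<d(j,p,q)\ \text{for some $p\in\Z$ and $q\geq1$}\big\}
\]
is open. It is also dense, since it contains an interval to the right of every rational number. By Baire's theorem, some
$\theta$ belongs to all these sets. Let $(p_j,q_j)$ be corresponding pairs, and put
\[
\delta_j:=q_j\theta-p_j\,,\quad \eta_j:=\eta(j,p_j,q_j) \quad\text{and}\quad t_j:=\frac{1}{\eta_j\delta_j}>j\,.
\]
Proposition~\ref{prop:sum} gives $H\in C^\infty(N_\theta)$ with $\rho(H)=0$ and $\|\phi^t_H\|\to\infty$. Together
with~(\ref{eq:liouville}), it also gives
\[
\|\phi_H^{t_j}\| \geq \frac{\kappa}{\delta_j} = \kappa\,\eta_j\,t_j \geq j\,G(t_j)\,.
\]
This proves part (i) of Theorem~\ref{thm:gap}. \qed

\subsection{The gap on a fixed manifold} \label{ssec:gap}

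In Application 4 the manifold depends on $G$. We finish by proving part (ii) of Theorem~\ref{thm:gap}, which says that this
cannot be avoided.

Fix a Riemannian metric on $M$. Let $\mathcal B$ be the set of $H\in C^\infty(M)$ with mean zero and $|dH|\leq1$. Its closure
$\overline{\mathcal B}$ in $C^0(M)$ is compact, by the Arzel\`a--Ascoli theorem. Consider the functions
\[
\rho_j(H):=2^{-j}\,\big\|\phi_H^{2^j}\big\|\,,\quad H\in\mathcal B\,.
\]
By~(\ref{eq:lipschitz}) they are $2$-Lipschitz in the $C^0$ norm, so they extend to $\overline{\mathcal B}$. By subadditivity
they decrease with $j$. Their limit is again $2$-Lipschitz, and it agrees with $\rho$ on $\mathcal B$. By Dini's theorem the
convergence is uniform. Hence
\[
G_M(t):=1+\sup\big\{\|\phi_H^t\|\,:\ H\in\mathcal B\,,\ \rho(H)=0\big\}
\]
satisfies $2^{-j}G_M(2^j)\to0$. Every $H\in\mathcal B$ has $\osc H\leq\diam M$, so dividing $t$ by $2^j$ with remainder gives
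\[
G_M(t)\leq 1+\frac{t}{2^j}\,G_M(2^j)+2^j\diam M\,,\ \forall\, j\,.
\]
It follows that $G_M$ is sublinear.

Finally, let $H\in C^\infty(M)$ have $\rho(H)=0$. We can assume that it has mean zero. For an integer $p\geq\max(1,\max|dH|)$
we have $H/p\in\mathcal B$ and $\rho(H/p)=0$. Therefore
\[
\|\phi_H^t\|=\big\|(\phi_{H/p}^t)^p\big\|\leq p\,G_M(t)\,. \qed
\]

\end{document}
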